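\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Stretched double exponential growth without boundary]{Stretched double exponential growth of the vorticity gradient for the 2D incompressible Euler equations without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, unforced, finite energy solutions of the Euler equations on $\R^2$ whose vorticity gradient exceeds $\exp(\exp(t^\gamma))$ at all large times, where $\gamma>0$ is an absolute constant. Along a sequence of times, this growth is generic. On $\T^2$, for every large $t$, some smooth datum in the unit ball of $C^k$ produces a gradient of size $\exp(\exp(t^{\gamma/k}))$ at time $t$.
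\end{abstract}

\maketitle

\section{Introduction and notation}
\subsection{Introduction}
This paper concerns the creation of small scales by the 2d incompressible Euler equations on the plane and on the torus:
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Smooth solutions are global, and $\|\nabla\omega(t)\|_{L^\infty}$ grows at most double exponentially \cite{W,Y}. Kiselev and \v Sver\'ak \cite{KS} showed that this rate is attained in the disk, and Zlato\v s \cite{Z2} did so in the half-plane. In both works a wall keeps the solution near the Bahouri--Chemin patch \cite{BC}, whose strain is infinite at the corner. It was asked in \cite{KS} whether such growth can occur in the bulk of the fluid.

Without a boundary, the known lower bounds are far smaller. For smooth data on $\T^2$ the best rate is superlinear \cite{D1,JYZ}. Exponential growth is known there for $C^{1,\alpha}$ data, and for the Hessian of smooth solutions \cite{Z1}. Denisov obtained double exponential amplification on a finite time interval, starting from data with a large gradient \cite{D2}, and double exponential merging of patches under a prescribed stirring \cite{D3}. Alazard and Said \cite{AS} proved that unbounded growth is generic. On $\R^2$, Chen and Zhang \cite{CZ} recently found double exponential growth for a solution with infinite energy and unbounded initial velocity and strain. For finite energy and data in every Sobolev space, they reach every rate $e^{o(t)}$ along a sequence of times.

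There are also results indicating that the symmetric scenario of \cite{KS} is hard to move into the interior. Hoang and Radosz \cite{HR} exclude double exponential growth at a hyperbolic point under conditions on the inflow. Elgindi and Huang \cite{EH} show that the Bahouri--Chemin patch on $\T^2$ is a limit of smooth steady states, so that being close to it forces no growth at all.

Here we show that the feedback behind the double exponential bound, in which small scales create strain and strain creates smaller scales, does operate in the bulk of a smooth, unforced flow of finite energy.

\subsection{Main results}
Let $H^\infty$ be the Fr\'echet space of divergence-free fields in $\bigcap_sH^s(\R^2)$. Our first theorem is set in the plane.

\begin{theorem}\label{plane}
There are an absolute constant $\gamma>0$ and a field $u_0\in H^\infty$, with $\omega_0\in L^1$, such that the solution of \eqref{euler} satisfies
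\begin{equation}\label{growth}
\|\nabla\omega(t)\|_{L^\infty(\R^2)}>\exp\big(\exp(t^\gamma)\big)
\end{equation}
for all sufficiently large $t$. Moreover:
\begin{itemize}
\item The data for which \eqref{growth} holds at all large times are dense in $H^\infty$.
\item The data for which \eqref{growth} holds along a sequence $t_n\to\infty$ form a dense $G_\delta$ subset of $H^\infty$.
\end{itemize}
\end{theorem}

The second theorem limits every a priori estimate on $\T^2=\R^2/\mathbb Z^2$.

\begin{theorem}\label{torus}
For every $k\ge1$ and every sufficiently large $t$, there is a mean-zero $\omega_0\in C^\infty(\T^2)$ with $\|\omega_0\|_{C^k}\le1$ and
\[
\|\nabla\omega(t)\|_{L^\infty(\T^2)}\ge\exp\big(\exp(t^{\gamma/k})\big).
\]
\end{theorem}

\begin{remark}
In particular, the double exponential bound cannot be replaced by $\exp(Ct^n)$, for any $n$, on bounded subsets of $C^k(\T^2)$. We do not reach the full rate $\exp(e^{ct})$, and our $\gamma$ is small. In Theorem \ref{torus} the datum depends on $t$, so the question for a single solution on $\T^2$ remains open.
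\end{remark}

Both theorems follow by scaling from a construction on $[0,T]$ whose cost is only polynomial in $T$.

\begin{theorem}\label{finite}
There is an absolute constant $C_*\ge2$ with the following property. For every $k$ there is $c>0$ such that, for all large $T$, both on $\R^2$ and on $\R^2/T^{C_*}\mathbb Z^2$, there is a smooth mean-zero $\omega_0$ satisfying:
\begin{itemize}
\item $\omega_0$ is supported in $\{|z|\le T^{C_*}/4\}$, and $\|\omega_0\|_{C^j}\le T^{C_*(j+1)}$ for $0\le j\le k$;
\item $\|\nabla\omega(t)\|_{L^\infty}\ge\exp(\exp(c\sqrt t))$ for $0\le t\le T$.
\end{itemize}
\end{theorem}

\subsection{Main ideas of the paper}
A patch with a right angle, smoothed at scale $e^{-L}$, has a strain of order $L$ at the corner. We let such a patch fill the cell between two saddles of an open flow. At each saddle the incoming edge is peeled off and carried away, as in the vortex stripping of \cite{LD}. The outgoing edge is created anew by the strain and is thinner. It then becomes the incoming edge of the other saddle. One cycle takes a time of order $\log L$ and multiplies $L$ by a fixed factor, so that $L\approx e^{c\sqrt t}$.

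This requires the separatrix to stay unbroken up to an error $e^{-CL}$, and no symmetry enforces that. We therefore cancel its Melnikov function \cite{Me} exactly, using a weak smooth vorticity that is stored upstream in the initial datum. The piece that acts at frequency $1/d$ passes at distance $d$ from the separatrix and has size $d^\nu$. As in Dyn'kin's description of H\"older classes \cite{Dy}, its size alone makes its velocity $C^\nu$ on the separatrix.

The stripped vorticity is rough and affects the Melnikov function in a way that we cannot linearize. Following \cite{EH}, we use the Schauder theorem, which only requires an invariant set. The unknown is a smooth curve that moves with the true velocity, except that the field of the thin transition layer is mollified. A weighted moment estimate then shows that the true front stays close to this curve.

\subsection{Organization of the paper}
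Section 2 introduces a singular steady state and solves a linear control problem for its separatrices. Section 3 contains the fixed point argument. Theorem \ref{finite} is proved in Section 4, and Theorems \ref{plane} and \ref{torus} in Section 5. Four technical lemmas are proved in the appendix.

\subsection{Notation}
\begin{itemize}
\item We write $z=x+iy$ and $K*\omega=\nabla^\perp\Delta^{-1}\omega$.
\item In Sections 2--4 all vorticities are even in $z$. We describe the right half of the picture, and every definition is repeated for its mirror image under $z\mapsto-z$.
\item $\chi$ is a smooth cutoff, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$.
\item $\chi_0$ is a smooth nondecreasing function with $\chi_0=0$ on $(-\infty,-1]$ and $\chi_0(s)+\chi_0(-s)=1$.
\item $\nu=N+\frac12$ with $N$ an integer, and $\|f\|_\sigma$ is the norm of $f$ in $C^\nu([\sigma-1,\sigma+1])$.
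\item $m$, $C_0$ and then $M$ are large absolute constants, and $N\ge100C_0(k+1)$. The remaining parameters are chosen in the order
\[
\delta^{-1},\quad j_0,\quad T_1,\quad A,\quad \kappa^{-1},\quad\epsilon^{-1},\quad T,
\]
each large in terms of the preceding ones. We put $\eta=T^{-M}$.
\item $C$ and $c$ may depend on $N$. The constant $C_1$ may also depend on $\delta,j_0,T_1$, then $C_A$ also on $A$, and $C_\kappa$ also on $\kappa$.
\item $o(1)$ tends to zero when first $T\to\infty$ and then $\epsilon\to0$.
\end{itemize}

\section{A singular steady state and its separatrices}
We work in a frame rotating with angular velocity $\frac12$, where the velocity is $-\frac i2z+K*\omega$. In Section 3, five concentrated vortices will produce, up to a small error, the flow
\[
U_0=\nabla^\perp\Psi_0,\qquad \Psi_0=\log|z|-\tfrac12y^2 .
\]
This is a point vortex in a Couette flow. It has saddles at $\pm i$ with rate $\sqrt2$, joined by the two arcs $|z|^2=e^{y^2-1}$, $|y|<1$. The other four separatrices go to infinity.

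\subsection{The steady state}
For $p$ near $i$, we parametrize the plane by $p\tanh(w/2)$, where $w=\sigma+i\theta$. The points $\pm p$ correspond to $\sigma=\pm\infty$, and $z\mapsto-z$ becomes $w\mapsto-w$. We call $|\sigma|$ the \emph{depth}, and we set
\[
r=e^{-|\sigma|},\qquad S=1+\frac{\epsilon|\sigma|}{2\pi}.
\]

\begin{lemma}\label{steady}
For small $\epsilon$ there are a point $p=iy_*=i+O(\epsilon)$ and a domain $D_*$, symmetric in both axes and with corners at $\pm p$, such that $\Psi=\Psi_0+\epsilon\Delta^{-1}\one_{D_*}$ is constant on $\partial D_*$ and $\nabla\Psi(p)=0$. Also $\partial_x\Psi>0$ for $x>0$. Let $V_*$ be the field $U=\nabla^\perp\Psi$ in the variable $w$. The following hold uniformly in $\epsilon$.
\begin{itemize}
\item[(a)] The right half of $\partial D_*$ is a graph $\theta=\theta_*(\sigma)<0$, traversed with speed $\dot\sigma=a_*(\sigma)\asymp S$. The functions $\theta_*$ and $a_*/S$ are even and bounded with all their derivatives. They converge in $C^\infty_{\rm loc}$ to those of $U_0$ as $\epsilon\to0$. Moreover $|a_*-S|\le C$ and $|a_*'|+S|\theta_*'|\le C(\epsilon+r)$.
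\item[(b)] At depth $|\sigma|\ge1$, the field $V_*$ differs by $O(\epsilon+r)$ from the linear flow about the corner with stream function $\frac12(Ex^2-(E+1)y^2)$. Here $E=E(\sigma)\ge\frac12$, $|E-S|\le C$ and $|E'|\le C\epsilon$.
\end{itemize}
\end{lemma}

The proof is given in the appendix. Let $\mu=-\partial_\theta\Psi(\sigma,\theta_*)=a_*|p|^2(\cosh\sigma+\cos\theta_*)^{-2}$, and let $V_*^e$ be a smooth extension of $V_*|_{D_*}$ with derivatives $O(S)$. Since the flow conserves $\Psi$,
\begin{equation}\label{lin}
\im\big[(1-i\theta_*')V_*^e(\sigma,\theta_*+\vartheta)\big]=-a_*\frac{\mu'}{\mu}\vartheta+O(S\vartheta^2).
\end{equation}

Fix a small $\theta_0$ and a large $\sigma_1$, both absolute. The \emph{collar} is the set $|\theta-\theta_*|<\theta_0$. At depth at least $\sigma_1$, each corner has four sectors of half-width $\theta_0$ around its separatrices. The two incoming sectors are a collar and the \emph{entrance}. The two outgoing sectors are the other collar and the \emph{exit}. The outer side of the right collar faces the exit at $p$ and the entrance at $-p$. Lemma \ref{steady} has two consequences.
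\begin{itemize}
\item[(S1)] Suppose $|V-V_*|\le cS$ with $c$ small. Along $V$, the depth increases at a rate $\asymp S$ in the incoming sectors and decreases at such a rate in the outgoing ones. Between sectors, trajectories move from an incoming one to an adjacent outgoing one, and the depth changes by $O(1)$ on the way. The same holds with half-width $\theta_0/8$.
\item[(S2)] Suppose also that the velocity is within $T^{-2}$ of $U$ at depth at most $\sigma_1$. A trajectory leaving through the exit then stays in $\mathcal E=\pm\{x>0,\ y>y_*\}$ for a time $T$, with $\frac d{dt}|x|\ge c$ and $|z|\le CT\log T$. The reflected statement holds backward in time for the entrance.
\end{itemize}
For (S2), note that $U^x=y(1-|z|^{-2})+O(\epsilon)$ and $0\le U^y\le C/|z|$ when $x>0$.

\subsection{The Biot--Savart law near a moving corner}
Let $Y_q$ be a smooth even function, linear in $q\in\mathbb C$ and supported near $\pm i$, with $\nabla^\perp Y_q=q$ near $i$. Its time-one map $\Theta_q$ preserves area and is the translation by $q$ near $p$. When the corner is at $p+q(t)$, we use the coordinates
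\[
z=\Theta_q(\zeta),\qquad\zeta=p\tanh(w/2).
\]
Collars, sectors and $\mathcal E$ refer to the variable $\zeta$. For an odd field $v$, let $\V[v]$ be the value of $\dot w$ when $\dot z=v$ and $\dot q=v(p+q)$. It is linear in $v$. If $v$ has an even stream function, so does $\V[v]$ written in the variable $\zeta$.

We use two facts about $\V[K*f]$ in the region $|z|\le2$, $\sigma\ge0$.
\begin{itemize}
\item[(B1)] Consider an element $d\sigma'd\theta'$ of unit vorticity in this region, with $|\sigma'-\sigma|\ge1$. Together with its mirror image, it contributes
\[
\frac i{2\pi}e^{2i(\theta-\theta')}\one_{\sigma'<\sigma}+O\big(e^{-|\sigma-\sigma'|}+e^{-\sigma'}\big).
\]
The error bound persists under differentiation in $w$, and the derivative in $q$ is $O(e^{-\sigma'})$. This is the Taylor expansion of $(z-z')^{-1}-(p+q-z')^{-1}$, as in the key lemma of \cite{KS}.
\item[(B2)] The velocity of a patch is Lipschitz near a $C^\nu$ arc of its boundary, and is $C^\nu$ up to the arc from each side \cite[Chapter 8]{MB}. Its trace on the arc is a locally Lipschitz function of the parametrization, from $C^\nu$ to $C^\nu$. Indeed,
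\[
\overline{K*\one_\Omega}(z)=\frac1{4\pi}\oint_{\partial\Omega}\frac{\bar z'-\bar z}{z'-z}\,dz',
\]
and the Cauchy singular integral is real analytic in the contour and the density in $C^\nu$ \cite{LP}. We apply this to the part of the patch within a bounded range of depths, after rescaling by $r$. The constants are uniform, since the rescaled steady arcs are bounded in $C^\infty$.
\end{itemize}

\subsection{On the control of the Melnikov function}\label{control}
For $d\ge0$, let $Z_d(s)$ be the trajectory of $U_0$ with $Z_d(0)=e^{d-1/2}$. Thus $Z_0$ is the right arc. For $d>0$, the curve $Z_d$ comes from infinity, passes to the right of the arc, and returns to infinity. A \emph{sheet} of level $d$ and density $f$ is the vorticity
\[
\int f(\tau')\big(\delta_{Z_d(t-\tau')}+\delta_{-Z_d(t-\tau')}\big)d\tau' .
\]
If $\psi$ is its stream function, its Melnikov function is
\begin{equation}\label{mel}
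\int_\R\partial_s\big[\psi(Z_0(s),t)\big]_{s=t-\tau}\,dt=-(k_d*f)'(\tau),
\end{equation}
where
\[
k_d(\tau)=\frac1{2\pi}\int_\R\log\Big|\frac{Z_d(s+\tau)^2-Z_0(s)^2}{Z_d(s+\tau)^2+1}\Big|\,ds .
\]
For fixed $d>0$, the kernel $k_d$ and all its derivatives are $O((1+|\tau|)^{-2})$. The next lemma is proved in the appendix.

\begin{lemma}\label{nonzero}
For every $\xi\in\R$ there is $d>0$ with $\widehat{k_d}(\xi)\ne0$.
\end{lemma}

At high frequency we use the scaling limit of $-k_d'$. Let $b(s)=\partial_dZ_d|_{d=0}/\dot Z_0$. Since $\Psi_0(Z_d)=d-\frac12$, we have $\im b=-|\dot Z_0|^{-2}$. Also $|b|\le Ce^{2\sqrt2|s|}\le C|\im b|$. Set
\[
\mathfrak k(u)=-\frac1{2\pi}\re\int_\R\frac{ds}{u+b(s)},\qquad\text{so that}\qquad\widehat{\mathfrak k}(\xi)=\frac i2\int_\R e^{i\xi\overline{b(s)}}ds\quad(\xi>0).
\]
The last integral diverges logarithmically as $\xi\to0$. Hence $\widehat{\mathfrak k}$ is smooth and nonzero on $0<|\xi|\le\xi_0$, for some $\xi_0>0$.

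Now let $G$ be a function on $I=[T_1,T-T_1]$ with $\|G\|_{C^{\nu+1}}\le\eta$. Extend it to $\R$ by a bounded linear operator. Write $G=G_{\rm lo}+\sum_{j\ge j_0}G_j$, where $G_j$ is the Littlewood--Paley piece with $2^{j-1}\le|\xi|\le2^{j+1}$. We associate to $G$, linearly, two families of sheets.
\begin{itemize}
\item \emph{Low sheets.} By Lemma \ref{nonzero}, compactness and Wiener's lemma, there are finitely many levels $d$ and densities $f_d$ with $\sum k_d*f_d=-G_{\rm lo}$ and $|f_d|\le C_1\eta$.
\item \emph{High sheets.} For $j\ge j_0$, let $d=d_j=\xi_02^{-j-2}$ and $\widehat{f_d}(\xi)=\widehat{G_j'}(\xi)/\widehat{\mathfrak k}(d\xi)$. Then $|f_d|\le C\eta d^\nu$.
\end{itemize}
Let $v^0=\nabla^\perp\psi^0$ be the velocity of the low sheets, with $\tau'$ restricted to $[0,T]$. Let $q^0$ be the bounded solution on $\R$ of $\dot q^0=DU_0(i)q^0+v^0(i,t)$. Then $|q^0|\le C_1\eta$.

\section{On the existence of an unbroken separatrix}
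\subsection{The invariant set}
Let
\[
L(t)=\exp\sqrt{\kappa^2\epsilon^3t+\log^2(100M\log T)},\qquad L_1=(1-2\kappa)L .
\]
Then $e^{-L/50}\le\eta^2$. As $T\to\infty$ we have $\sqrt L\ll L'\ll L$, and
\begin{equation}\label{slow}
|L(t')/L(t)-1|\le\kappa^2\quad\text{if }|t'-t|\le\epsilon^{-3}\log L(t).
\end{equation}
A trip from depth $0$ to depth $2L$ at speed $\asymp S$ takes a time $O(\epsilon^{-1}\log L)$, so \eqref{slow} applies to it. Define
\[
\alpha_1=A\eta(1+\log S)^m,\qquad h=\min\big(1,e^{(|\sigma|-L_1)/2}\big),\qquad\alpha=\min(\alpha_1,A\kappa)+A\kappa h .
\]
We have $\alpha\le\min(2A\kappa,\,C_A\eta e^{|\sigma|/2})$, and $\alpha_1\le\eta^{1/2}$ for $|\sigma|\le2L$. We will often use that $Lh\le\eta^2$ for $|\sigma|\le L/2$, while $\kappa S\gg1$ and $S\gg L'$ for $|\sigma|\ge L/2$.

The width of the front will be $R=\kappa^2e^{-\Lambda_+}$, where
\[
\Lambda=2L^*-2|\sigma|-\kappa\sigma,\qquad L^*=L\big(t-\epsilon^{-2}\operatorname{arsinh}\sigma\big)
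\]
for $|\sigma|\le2L$, and $\Lambda=-\infty$ otherwise. By \eqref{slow}, $|L^*/L-1|\le\kappa^2$. So $\Lambda$ vanishes at depth $(1+\frac\kappa2+O(\kappa^2))L$ on the outgoing end $\sigma<0$, and at depth $(1-\frac\kappa2+O(\kappa^2))L$ on the incoming end $\sigma>0$.

Let $\K$ be the set of all $(G,q_1,\vartheta,a,\mathsf c)$, with the last four entries defined for $0\le t\le T$, such that:
\begin{itemize}
\item $G(T_1)=0$ and $\|G\|_{C^{\nu+1}(I)}\le\eta$;
\item $|q_1(t)|\le\delta\eta$ and $|\dot q_1|\le\eta$;
\item $|\vartheta(\sigma,t)|\le\alpha$, $\|\vartheta\|_\sigma\le A\alpha$ and $|\partial_t\vartheta|+|\partial_\sigma\partial_t\vartheta|\le A^2S\alpha$;
\item $\|a(\cdot,t)-a_*\|_\sigma\le A^2S\alpha$;
\item $\mathsf c(z,t)$ is even, is supported in $|z|\le T^2$, and $|\mathsf c|\le\eta^{1/2}$.
\end{itemize}
We use locally uniform convergence for $G,q_1,\vartheta$, and weak-$*$ convergence for $a/S$ and $\mathsf c$. Then $\K$ is convex, compact and metrizable.

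An element of $\K$ determines the corner displacement $q=q^0+q_1$ and the curve $\Gamma(t)=\{\theta=\theta_\Gamma\}$, where $\theta_\Gamma=\theta_*+\vartheta$. Let $D(t)$ be the domain between $\Gamma$ and its mirror image. Put $n=\theta-\theta_\Gamma$, which is positive on the side of $D$. The control vorticity is $\omega_c=\mathsf c\min(1,\dist(z,D))$.

Extend $a$ by $a_*$ for $t\notin[0,T]$. We label each solution of $\dot\sigma=a$ by $\tau=\int_\R(\one_{t>0}-\chi_0(\sigma(t)))\,dt$, and call it $\sigma_\tau(t)$. Along it, the logarithm of $\partial_\tau\sigma_\tau/a_*$ changes at the rate $a_*\partial_\sigma(a/a_*)=O(A^2S\alpha)$. Therefore
\begin{equation}\label{label}
|a_*\partial_\sigma\tau+1|\le C_A\eta e^{|\sigma|},\qquad|\partial_\sigma\tau|\le Ce^{|\sigma|/2}.
\end{equation}
We also have $|\partial_\sigma a|\le C(\epsilon+r+C_A\kappa)a$ and $\|a\|_\sigma\le Ca$. Hence composition with the flow from $\sigma$ to $\sigma'$ costs at most a factor $Ce^{|\sigma-\sigma'|/10}$ in local $C^\nu$ norms.

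\subsection{The definition of the map}
We construct a new element $(G^\sharp,q_1^\sharp,\vartheta^\sharp,a^\sharp,\mathsf c^\sharp)$ in four steps.

\smallskip
\noindent\emph{Step 1: the patch and the strong vortices.} Let $Q=\eta^{-2}$ and $\rho=Q^{-100}$. A \emph{core} is a uniform disk of radius $\rho^{10}$, mollified at scale $\rho^{30}$. Put
\[
x_1=\frac{1+\sqrt{19}}{24},\qquad x_2=x_1+\frac14,\qquad\lambda=\frac{1-x_2}{4x_1}\approx0.59 .
\]
Let $\varrho_0$ consist of:
\begin{itemize}
\item a core of circulation $2\pi$ at the origin;
\item cores of circulation $2\pi x_1\lambda Q^2$ at $\pm Q\sqrt\lambda$;
\item cores of circulation $2\pi x_2(1-\lambda)Q^2$ at $\pm iQ\sqrt{1-\lambda}$;
\item a smooth radial ring in $Q^{10}<|z|<2Q^{10}$.
\end{itemize}
Let $\varpi_0$ be $\one_{D(0)}$ mollified at scale $e^{-10L(0)}$. We choose the strength of the ring so that $\epsilon\varpi_0+\varrho_0+\omega_c^\sharp(0)$ has mean zero. The last term is defined in \eqref{c0} below, and its integral depends only on $G$. Let $\varpi,\varrho$ be the Yudovich solution transported by
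\[
u=-\tfrac i2z+K*(\epsilon\varpi+\varrho+\omega_c),
\]
with $\omega_c$ given. Finally, set
\[
v_{\rm ext}=-\tfrac i2z-U_0+K*\big(\varrho\one_{\{|z|<1/20\}\cup\{|z|>Q/10\}}\big).
\]

On the torus, of side at least $20Q^{10}$, the kernel in $u$ is the periodic one. On $|z|\le 6Q^{10}$ it differs from the planar kernel by a smooth odd field whose derivatives of order $j$ are $O(Q^{-10(j+1)})$. We include the effect of this difference in $v_{\rm ext}$. Nothing else changes.

\smallskip
\noindent\emph{Step 2: a truncated velocity.} The \emph{admissible set} $\mathcal Z(t)$ consists of:
\begin{itemize}
\item the points of the collars where $|n|<2R$ or $\Lambda<2$;
\item the points outside the collars that have depth greater than $L_1$ or lie in $\mathcal E\cap\{|z|<T^2\}$.
\end{itemize}
Consider the three numbers
\begin{equation}\label{three}
\eta^{-2}\|v_{\rm ext}\|_{C^{N+3}(\frac1{10}\le|z|\le T^2)},\qquad\eta^{-4}\int_{\mathcal Z}|\varpi-\one_D|,\qquad e^{2L_1}\int_{\mathcal Z\cap\{|\sigma|>\sigma_1\}}|\varpi-\one_D| .
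\end{equation}
Let $\varsigma(t)\in[0,1]$ be a continuous function of them which equals $1$ if all are at most $\frac12$, and equals $0$ if one exceeds $1$. Put $\omega'=\varsigma(\varpi-\one_D)\one_{\mathcal Z}$.

To obtain $\tilde\omega'$ from $\omega'$, replace each element of $\omega'$ lying in a collar by a smooth radial bump of the same mass and of radius $r\ell$, where $\ell=c\,e^{-\Lambda_+/(10\nu)}$. The function $\Lambda_+$ varies by at most $1$ across such a bump. On $\frac1{10}\le|z|\le T^2$, define
\[
v=U_0+\varsigma v_{\rm ext}+K*(\epsilon\one_D+\epsilon\omega'+\omega_c),
\]
and define $\bar v$ in the same way with $\tilde\omega'$ in place of $\omega'$. By Newton's theorem, the field $u'=\V[v-\bar v]$ only involves sources within $w$-distance $C\ell$. In particular, $v=\bar v$ at the corner, and
\begin{equation}\label{crude}
|u'|\le C(1+\Lambda_+)e^{-\Lambda_+}.
\end{equation}
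At depth at most $L/4$, this is at most $e^{-L}$.

\smallskip
\noindent\emph{Step 3: the new control.} For high sheets let $\chi_d(\tau)=\chi(2C_0\log(1/d)/L(\tau))$, and for low sheets let $\chi_d=1$. We will add two artificial terms to the normal velocity of $\Gamma$:
\[
F_{\rm tail}=\frac{a\chi_0'(\sigma)}{\mu}\sum_{j\ge j_0}\big[(1-\chi_{d_j})G_j'\big](\tau(\sigma,t)),\qquad F_{\rm drain}=\kappa S\chi_0(1-2\Lambda)\one_{\sigma>0}.
\]
The first stands in for the highest sheets. It satisfies $\|F_{\rm tail}\|_\sigma\le C\eta$, and its $C^1$ norm is at most $e^{-9L}$ by the choice of $N$. The second lets fluid leave $D$ deep in the incoming end.

For a general element of $\K$, the curve $\Gamma$ does not move with $v$. We correct this by setting
\[
\hat V=\V[v]+\chi(n/\theta_0)\chi(\sigma/L)\,\mathsf D,\qquad\mathsf D=a+i(\partial_t\vartheta+a\theta_\Gamma'-F_{\rm tail})-\V[\bar v]\big|_\Gamma .
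\]
For each sheet and each $\tau'\in[0,T]$ with $\chi_d(\tau')\ne0$, we choose a \emph{target} in the $\zeta$-plane. For a low sheet it is $Z_d(0)$. For a high sheet it is the point of $\Gamma(\tau')$ with label $\tau'$, shifted by $d\,e^{-1/2}$. Let $X_d(\tau')$ be the initial position of the trajectory of $\hat V$ that is at the target at time $\tau'$. With $\varphi_b$ a radial mollifier of radius $b$, put
\begin{equation}\label{c0}
\omega_c^\sharp(z,0)=\sum_d\sum_\pm\int_0^T(\chi_df_d)(\tau')\,\varphi_{b_d}\big(z\mp X_d(\tau')\big)\,d\tau',\qquad b_d=(d/T)^{C_0}.
\end{equation}
Only finitely many sheets contribute. Let $\omega_c^\sharp(t)$ be the push-forward of this density by the flow of $\hat V$, and let $\mathsf c^\sharp=\omega_c^\sharp/\min(1,\dist(z,D))$.

\smallskip
\noindent\emph{Step 4: the new curve.} Let $\bar v^\sharp$ be $\bar v$ with $\omega_c^\sharp$ in place of $\omega_c$, and let $\mathsf V=\V[\bar v^\sharp]|_\Gamma$. With $\chi_1=\chi_0((1+3\kappa)L-|\sigma|)$, set
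\[
a^\sharp=a_*+\chi_1(\re\mathsf V-a_*),\qquad F=\chi_1\Big(\im\big[(1-i\theta_*')\mathsf V\big]+a\frac{\mu'}\mu\vartheta+F_{\rm tail}+F_{\rm drain}\Big).
\]
Let $\vartheta^u$ and $\vartheta^s$ be the solutions $\vartheta^\bullet$ of
\begin{equation}\label{transport}
(\partial_t+a\partial_\sigma)(\mu\vartheta^\bullet)=\mu F
\end{equation}
that vanish at $t=0$ and at $t=T$, respectively. Their difference is given by the Melnikov function:
\[
\mu(\vartheta^u-\vartheta^s)=\M(\tau):=\int_0^T(\mu F)(\sigma_\tau(t),t)\,dt .
\]
Let $\sigma_0(t)=CT_1(2t/T-1)$, with $C$ so large that all points with $|\sigma-\sigma_0|\le1$ have labels in $I$. Define
\[
\vartheta^\sharp=\vartheta^u+\chi_0(\sigma-\sigma_0)(\vartheta^s-\vartheta^u),\qquad G^\sharp(\tau)=G(\tau)-\int_{T_1}^\tau\M .
\]
Finally, $q_1^\sharp$ is the bounded solution on $\R$ of
\[
\dot q_1^\sharp=DU_0(i)q_1^\sharp+\one_{[0,T]}\big(\bar v^\sharp(p+q)-DU_0(i)q-v^0(i)\big).
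\]

The main result of this section is the following.

\begin{lemma}\label{invariant}
The map defined above sends $\K$ continuously into $\K$.
\end{lemma}

\subsection{Some technical lemmas}
Put
\[
H=\int_1^S\alpha_1\,dS,\qquad\mathcal R=C_1(\eta+\kappa Sh)+C_A(\epsilon+\eta^{1/2}S)\alpha_1 .
\]
The constant $2$ in the next lemma will be important.

\begin{lemma}[Velocity estimates]\label{velocity}
Let $|\sigma|\le(1+4\kappa)L$.
\begin{itemize}
\item[(a)] The trace on $\Gamma$ of $\V[\bar v-K*\omega_c]-V_*^e$ is at most $2H+\mathcal R$ in absolute value, and at most $CH+\mathcal R$ in the norm $\|\cdot\|_\sigma$.
\item[(b)] For $\frac1{10}\le|z|\le2$ we have $|\V[v]-V_*|\le(\eta^{1/3}+C_A\kappa h)S$. At depth at most $\sigma_1$ we have $|v-U|\le\eta^{1/3}$.
\item[(c)] Let $w=w_0+in$ with $w_0\in\Gamma$ and $|n|\le\theta_0/2$, and let $V=\V[\bar v]$. Then $|V(w)-V(w_0)|\le CS|n|$, and
\[
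\im\big[(1-i\theta_\Gamma')(V(w)-V(w_0))\big]=\big(2\sgn(\sigma)\re V(w_0)+O(\mathsf e)\big)n,
\]
where $\mathsf e=\epsilon+r+S(|n|+\eta^{1/3}+C_A\kappa^2h)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The displacement $q$ and the field $\varsigma v_{\rm ext}$ contribute at most $C_1\eta$. At depth $|\sigma'|$, the sets $D$ and $D_*$ differ by an angle of at most $2\alpha$. The main term in (B1) has modulus $\frac1{2\pi}$, so it contributes at most
\[
\frac\epsilon{2\pi}\int_0^{|\sigma|}2\alpha\,d\sigma'\le2H+C\epsilon A\kappa h\big(1+(|\sigma|-L_1)_+\big)\le2H+\kappa Sh .
\]
The error in (B1) and the local part in (B2) contribute $C_A\epsilon\alpha$.

By \eqref{three}, the $w$-mass of $\omega'$ in a unit range of depths beyond $\sigma_1$ is at most $Ch^4$. So by (B1), the sources in $\tilde\omega'$ at $w$-distance at least $c$ contribute at most $C\epsilon(h^2+\kappa Lh^4)+C\eta^4$. The nearer sources have been mollified, and their density is $O(e^{-\Lambda_+/2})$ in $C^{N+1}$. Since $\Lambda_+\ge2(L_1-|\sigma|)$, this is $O(h^2)$. All these terms are bounded by $\mathcal R$.

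(b) We argue in the same way, except for the local part. There we use $\|K*f\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}$ for $\omega'$, and the bound $C\alpha\log(1/\alpha)$ for the strip between $D$ and $D_*$. The control contributes $O(\eta^{1/2}T^2)$.

(c) Since $|\omega_c|\le\eta^{1/2}\dist(\cdot,D)$, we have
\begin{equation}\label{clip}
|K*\omega_c(z)-K*\omega_c(z_0)|\le C\eta^{1/2}|z-z_0|\log T\qquad(z_0\in\overline D).
\end{equation}
Take $\sigma\ge0$; the other case is symmetric. By (B1), (B2) and \eqref{clip}, near $w_0$ we have $V=\Sigma e^{2i\theta}+\frac i2+V_{\rm rem}$. Here $\Sigma=O(S)$ is a constant. Both $V_{\rm rem}$ and its Lipschitz constant at $w_0$ are $O(\epsilon+r+\eta^{1/3})$. Hence
\[
V(w)-V(w_0)=2i\big(V(w_0)-\tfrac i2\big)n+O(\mathsf e\,n).
\]
By Lemma \ref{steady}(a) and part (b), $\theta_\Gamma'\,(\im V(w_0)-\frac12)=O(\mathsf e)$. The claim follows.
\end{proof}

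By part (a) and \eqref{clip}, we have $|\mathsf D|+|\partial_\sigma\mathsf D|\le\eta^{1/3}S$ for $|\sigma|\le L/2$. So (S1) and (S2) apply both to $\V[v]$ and to $\hat V$.

\begin{lemma}[Trajectories of the control]\label{particles}
Let $X(t)$ be a trajectory of $\hat V$ starting in the bump of \eqref{c0} centered at $X_d(\tau')$.
\begin{itemize}
\item[(a)] At time $\tau'$ it is within $d^2/T$ of the target.
\item[(b)] For a high sheet, its depth never exceeds $\log(1/d)$, and $c|t-\tau'|-C\log(1/d)\le|X|\le T^2$. Its $w$-distance to the point of $\Gamma(t)$ with coordinate $\sigma$ and label $\tau$ is at least
\[
c\min\big(1,\ de^{|\sigma|}+e^{-|\sigma|/2}|\tau-\tau'|\big).
\]
\item[(c)] We have $|\mathsf c^\sharp|\le\eta^{1/2}$. The low sheets in $\omega_c^\sharp$ generate the velocity $v^0+o(\eta)$ in $C^{N+3}$ near $D$. The high sheet of level $d=d_j$ generates a velocity $O(\eta d)$ at the corner. Its contribution $V_j$ to $\V[\bar v^\sharp]$ satisfies
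\begin{equation}\label{Vj}
|\nabla_w^lV_j|\le C\eta\,d^{\nu-\max(l,3)}\quad\text{on }\Gamma,\qquad 0\le l\le N+1 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (b) for any trajectory that satisfies (a), and in particular for the center of the bump. Recall that $\log(1/d)\le L(\tau')/(4C_0)$. At time $\tau'$ we have $\sigma=o(1)+O(d)$ and $-n\asymp d$. While $|n|\le\theta_0/4$ and the depth is at most $L/4$, Lemma \ref{velocity}(c) and \eqref{crude} give
\[
\dot n=(2a\sgn\sigma+O(\mathsf e))n+O(e^{-L}),\qquad\dot\sigma=a+O(S|n|+e^{-L}).
\]
Thus $cde^{3|\sigma|/2}\le|n|\le Cde^{3|\sigma|}$ in both time directions. By Gronwall's inequality, $|\sigma-\sigma_{\tau'}(t)|\le C|n|$. With \eqref{label}, this gives the distance bound.

The trajectory reaches $|n|=\theta_0/4$ at a depth between $\frac13\log\frac1d-C$ and $\frac23\log\frac1d+C$. By (S1) and (S2) it then escapes through the exit, or backward in time through the entrance. This proves (b). For a low sheet, the trajectory is $Z_d(t-\tau')+o(1)$ on bounded time intervals, and beyond them it escapes as in (S2).

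To prove (a), let $\xi(t)$, for $t\le\tau'$, be the distance in the $\zeta$-plane from $X(t)$ to the central trajectory. At first that trajectory is at distance at least $c$ from $D\cup\mathcal E$. There the field differs from $U$ by $O(\eta^{1/3})$ in the log-Lipschitz norm. Along a streamline, the linearized flow of $U$ is triangular with unit diagonal in the frame $(U,U^\perp/|U|^2)$, so its norm is at most $T^2$. Duhamel's formula and Osgood's lemma then give $\xi\le T^Cb_d^{1/2}$, if $M$ and $C_0$ are large.

Near $D$, the trajectory stays at distance at least $cr$ from $\mathcal E$ until time $\tau'$. By (B1), (B2) and \eqref{crude},
\[
\dot\xi\le\big(CS+\eta^{1/4}|\log\xi|\big)\xi+e^{-L}.
\]
Here $e^{-L}\le b_d$. The integral $\int S\,dt$ is at most $C\log(1/d)$ for a high sheet, and at most $C_1$ for a low one. Hence $\xi(\tau')\le(T/d)^Cb_d^{1/4}$ for large $T$, with an absolute exponent $C$. This fixes $C_0$ and proves (a).

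We turn to (c). The divergence of $\hat V$ with respect to area is $O(\eta^{1/3}S)$. So a high sheet has density at most $C\eta Td^{\nu-1}b_d^{-2}$, and by (b) it lies at distance at least $cd$ from $D$. A low sheet has density at most $C_1\eta T^{1+2C_0}$ and stays at a fixed distance from $D$. This bounds $\mathsf c^\sharp$.

A unit pair of vortices at $\pm X$, with $|X|\ge2$, generates a field $O(|X|^{-2})$ near $D$. The claim on the low sheets now follows by dominated convergence. For a high sheet, a particle at $w$-distance at least $c$ contributes $O(d^{-2}(1+|X|)^{-2})$ to each derivative of $V_j$ and to the velocity at the corner. These contributions add up to $C\eta d^{\nu-2}\log(1/d)$. Closer particles exist only if $e^{|\sigma|}\le C/d$, and they contribute
\[
C\eta d^\nu e^{2|\sigma|}\int_{|u|\le e^{|\sigma|/2}}\big(de^{|\sigma|}+e^{-|\sigma|/2}|u|\big)^{-1-l}du\le C\eta\,d^{\nu-\max(l,3)} .\qedhere
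\]
\end{proof}

Dyadic summation of \eqref{Vj} shows that the high sheets contribute at most $C\eta$ to $\|\mathsf V\|_\sigma$. We combine this with Lemma \ref{velocity}(a) and \eqref{lin}. The quadratic terms are at most $C_AS\alpha^2\le\mathcal R$. Hence
\begin{equation}\label{F}
|F|\le2\Big(1+\frac CS\Big)H+\mathcal R,\qquad\|F\|_\sigma\le CH+\mathcal R,\qquad\|F\|_\sigma\le C_1\eta+o(\eta)e^{3|\sigma|/4}.
\end{equation}
The constant $C$ in the first bound is absolute.

\begin{lemma}[Key estimate for the Melnikov function]\label{key}
We have $\|G^\sharp\|_{C^{\nu+1}(I)}\le C\delta\eta$.
\end{lemma}

\begin{proof}
Write $F=F^0+F_{\rm hi}+F_{\rm tail}+F'$. Here $F_{\rm hi}$ is the contribution of the high sheets, and $F^0$ is the linearization of $F$ in $(q^0,v^0)$ at $\epsilon=0$. The proof of Lemma \ref{velocity}(a) and Lemma \ref{particles}(c) give
\begin{equation}\label{Fprime}
\|F'\|_\sigma\le C\delta\eta+o(\eta)\quad\text{for bounded }\sigma,
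\end{equation}
where the first term comes from $q_1$.

\smallskip
\noindent\emph{Estimate of the low frequencies.} In the variable $\zeta$, the linearized stream function is $\psi^0-(\partial_t+U_0\cdot\nabla)Y_{q^0}$. So at $\epsilon=0$, along $Z_0(s)$,
\[
\mu F^0=\partial_s\psi^0-(\partial_t+\partial_s)\partial_sY_{q^0}.
\]
The last term integrates to zero along $s=t-\tau$, $t\in\R$. Let $\M^0(\tau)$ be the integral of $\mu F^0$ along this line over $0\le t\le T$. By \eqref{mel} and the decay of $k_d$, the function $\M^0-G_{\rm lo}'$ has a primitive whose $C^{\nu+1}(I)$ norm is at most $\delta\eta$, once $T_1$ is large.

For bounded $|t-\tau|$, the curves $\sigma_\tau(t)$ converge in $C^\nu$, as functions of $\tau$, to those of $U_0$. By \eqref{F} and $\mu\asymp Se^{-2|\sigma|}$, large values of $|t-\tau|$ contribute arbitrarily little. With \eqref{Fprime}, we conclude that $F^0+F'$ contributes $\M^0+O(\delta\eta)$ to $\M$, in $C^\nu(I)$.

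\smallskip
\noindent\emph{Estimate of the high frequencies.} Let $\M_j$ be the contribution of $V_j$ to $\M$, and let $d=d_j$. In $\partial_\tau^N\M_j$, let $P_j$ be the term in which all derivatives fall on $V_j$. By \eqref{Vj}, the other terms and all lower derivatives of $\M_j$ are $O(\eta d^{1/2})$ in $C^{1/2}$. Their sum over $j\ge j_0$ is at most $\delta\eta$. Also $|P_j'|\le C\eta d^{-1/2}$. We claim that
\begin{equation}\label{Pj}
\big|P_j-(\chi_dG_j')^{(N)}\big|\le\delta^2\eta d^{1/2}\quad\text{on }I .
\end{equation}

By the proof of \eqref{Vj}, times with $|t-\tau|>T_2$ contribute $Ce^{-cT_2}\eta d^{1/2}$ to $P_j$. At the remaining times, particles with $|\tau-\tau'|>T_3d$ contribute $C(T_2)(T_3^{-N}+d)\eta d^{1/2}$. Choose $T_2$ and then $T_3$ large in terms of $\delta$, and take $T_1>T_2$.

In the remaining range put $s=t-\tau$ and $u=(\tau-\tau')/d$. In the variable $\zeta$, the field $\hat V-U_0$ has Lipschitz constant $o(1)$ at points of $\Gamma$ of bounded depth, up to an additive error $e^{-L}$. By Lemma \ref{particles}(a) and the choice of targets, the vector from the point of $\Gamma$ with label $\tau$ to the particle is therefore
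\[
d\,\dot Z_0(s)\big(u+b(s)+o(1)+O(d)\big).
\]
Insert this in the $N$-th derivative of the Biot--Savart kernel. Up to the errors just described, we obtain
\[
P_j(\tau)=\int(\chi_df_d)(\tau')\,d^{-1-N}\,\mathfrak k^{(N)}\Big(\frac{\tau-\tau'}d\Big)d\tau'=(\chi_dG_j')^{(N)}(\tau)+O(\eta d^{3/2}).
\]
This proves \eqref{Pj}, for $j_0$ large and then $\epsilon$ small.

Since $\sum_j\min(\delta^2d_j^{1/2},Cd_j^{-1/2}y)\le C\delta y^{1/2}$ for $y>0$, the errors in \eqref{Pj} add up to $O(\delta\eta)$ in $C^{1/2}$. The term $F_{\rm tail}$ contributes exactly $\sum(1-\chi_{d_j})G_j'$. Altogether, $\|\M-G'\|_{C^\nu(I)}\le C\delta\eta$.

\smallskip
\noindent\emph{Estimate of the primitive.} The stream function is even, so the flux through $\Gamma$ vanishes:
\[
\int|d\zeta/dw|^2\,(\im\mathsf V-\theta_\Gamma'\re\mathsf V)\,d\sigma=0 .
\]
The function $\mu F/a_*$ is the sum of this integrand, of $\partial_\sigma(\mu\vartheta)$, and of terms whose integral is $O(C_A\eta^2)$. Hence $\Pi(\sigma,t)=\int_{-\infty}^\sigma\mu F/a_*$ satisfies $|\Pi|\le C_1\eta e^{-|\sigma|}+C_A\eta^2$. Changing variables by \eqref{label}, we get
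\[
\int_{T_1}^\tau\M=\int_0^T\big[\Pi(\sigma_{T_1}(t),t)-\Pi(\sigma_\tau(t),t)\big]dt+O(C_AT\eta^2).
\]
The same identity holds for $\M^0$ and $F^0$. Now use \eqref{Fprime} and the bound $|F_{\rm hi}|+|F_{\rm tail}|+|G-G_{\rm lo}|\le C\eta2^{-j_0}$. We find $|\int_{T_1}^\tau(\M-G')|\le C\delta\eta$.
\end{proof}

\subsection{Proof of Lemma \ref{invariant}}
The bounds on $G^\sharp$ and $\mathsf c^\sharp$ have been proved, and the bound on $a^\sharp$ follows from Lemmas \ref{velocity}(a) and \ref{particles}(c). Since $U(p)=0$, the source in the equation for $q_1^\sharp$ is at most $C\eta2^{-j_0}+o(\eta)$. This gives the bounds on $q_1^\sharp$.

It remains to estimate $\vartheta^\sharp$. For $|\sigma|\le CT_1+2$, the last bound in \eqref{F} gives $\|\vartheta^u\|_\sigma+\|\vartheta^s\|_\sigma\le C_1\eta$, which suffices when $A$ is large. At greater depth, $\vartheta^\sharp$ is the integral of $\mu(\sigma')F/(\mu(\sigma)a)$ over the part of the characteristic with $|\sigma'|>|\sigma|$. There
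\[
\frac{\mu(\sigma')}{\mu(\sigma)a(\sigma')}\le\frac{e^{-2|\sigma'-\sigma|}}{S(\sigma)}\Big(1+\frac C{S(\sigma)}\Big)\big(1+C_A\alpha(\sigma')\big).
\]
The time dependence of $h$ is harmless. Indeed, $L'\ll a$ at depth at least $L/2$, and at smaller depth the terms containing $h$ contribute at most $\eta^2$, by \eqref{slow}. So the second bound in \eqref{F} gives $\|\vartheta^\sharp\|_\sigma\le C_1\alpha\le A\alpha$. The bounds on $\partial_t\vartheta^\sharp$ then follow from \eqref{transport}.

For the pointwise bound, put $l=1+\log S$. Since $(Sl^m)'=l^m(1+m/l)$, we have $H\le\frac l{m+l}S\alpha_1$. By the choice of $A$ and $\epsilon$, also $\mathcal R\le(m^{-1}+\eta^{1/3}S)\alpha_1+C_1\kappa Sh$. The first bound in \eqref{F} now gives
\[
|\vartheta^\sharp|\le\Big[\Big(1+\frac CS\Big)\Big(\frac l{m+l}+\frac1{mS}\Big)+\eta^{1/4}\Big]\alpha_1+C_1\kappa h,
\]
with an absolute $C$. As $l\le S$, the product in the bracket is at most $(l+3C+2)/(m+l)$. We take $m\ge3C+3$. Since $l\le T$ on the support of $\vartheta^\sharp$, the bracket is at most $1-\frac1{2T}+\eta^{1/4}\le1$. Hence $|\vartheta^\sharp|\le\alpha$.

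Finally, fix all parameters. The vector fields that we integrate have a common Osgood modulus in space. Their flows are therefore continuous under weak convergence in time, and so is the Yudovich solution of Step 1. The set $\mathcal Z$ and the numbers \eqref{three} vary continuously. The weakly convergent quantities $a,\partial_t\vartheta,\mathsf c$ enter $\hat V$ and $F$ affinely. So the map is continuous. \qed

\section{On the sharpening of the front}
By the Schauder--Tychonoff theorem, the map has a fixed point, which we fix from now on. For it, $\omega_c=\omega_c^\sharp$, $\dot q=v(p+q)$, and $\M=0$ on $I$. Thus $\vartheta$ solves \eqref{transport}. At depth at most $(1+3\kappa)L-1$, this means
\begin{equation}\label{curve}
a=\re\V[\bar v]\big|_\Gamma,\qquad\partial_t\vartheta+a\theta_\Gamma'=\im\V[\bar v]\big|_\Gamma+F_{\rm tail}+F_{\rm drain}.
\end{equation}
In particular $\mathsf D=0$ on the support of its cutoff, and $\omega_c$ is transported by $v$. It remains to remove the truncations.

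\begin{theorem}\label{untruncated}
For $0\le t\le T$ we have $\varsigma=1$ and $\varpi=\one_D$ outside $\mathcal Z$, and $\varrho$ vanishes on $\frac1{20}\le|z|\le Q/10$.
\end{theorem}

The proof uses two lemmas, which are proved in the appendix. The first avoids the logarithm in \eqref{crude}, which would be as large as $L$.

\begin{lemma}[Thin layer estimate]\label{layer}
Let $|f|\le1$ be supported in a small tubular neighborhood of a short arc of bounded curvature. Let $y$ be the signed distance to the arc, let $\beta\ge2$, and put $\mathcal I=\int|f||y|^{\beta-1}$. Then
\[
\int|f||y|^{\beta-2}|K*f|\le C_\beta\,\mathcal I,\qquad\sup_z\int\frac{|f(z')|}{|z-z'|}\,dz'\le C_\beta\,\mathcal I^{1/(\beta+1)} .
\]
\end{lemma}

\begin{lemma}[Confinement of the cores]\label{cores}
Let $\varrho+\omega_w$ solve the Euler equations on $[0,t^*]\subset[0,T]$. Suppose that $\omega_w$ is supported in $|z|\le T^2$, equals $\epsilon$ on $|z|\le\frac12$, and has $L^1\cap L^\infty$ norm $O(1)$. Then on $[0,t^*]$ the vorticity $\varrho$ vanishes on $\rho\le|z|\le Q/2$, and the first number in \eqref{three} is at most $\eta$.
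\end{lemma}

\subsection{Proof of Theorem \ref{untruncated}}
The assertions hold for small $t$. Let $[0,t^*]$ be the maximal interval on which they hold. On this interval $v=u$ in $\frac1{10}\le|z|\le T^2$. Hence $\omega=\epsilon\varpi+\varrho+\omega_c$ solves the Euler equations, and Lemma \ref{cores} applies. We show that the remaining assertions also hold with room to spare, which gives $t^*=T$.

Consider a fluid particle with $|n|\le\theta_0/2$ at depth at most $(1+2\kappa)L$. By \eqref{curve} and Lemma \ref{velocity}(c),
\begin{equation}\label{ndot}
\dot n=(2a\sgn\sigma+O(\mathsf e))n-F_{\rm drain}+O(|u'|+e^{-9L}).
\end{equation}
If $|n|\le2R$, then $\mathsf e\le C_A(1+\kappa^2S)$ and $\dot\sigma=a(1+O(\kappa^2))$. Since $\epsilon^{-2}\dot\sigma\ge3\sqrt{1+\sigma^2}$, the function $L^*$ decreases along the particle at a rate at least $L'$. Therefore
\begin{equation}\label{Ldot}
\dot\Lambda\le-(2\sgn\sigma+\kappa)a+C\kappa^2S-2L',\qquad|\dot\Lambda|\le CL .
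\end{equation}

\smallskip
\noindent\emph{Estimate of the moments.} Fix an even integer $\beta\ge8/\kappa$, and put
\[
W=\big(e^{\beta(1+\kappa/4)\Lambda}-e^{3\beta}\big)_+,\qquad\phi=-r^{-2}Wn^{\beta-1}\chi(n/\theta_0),\qquad J=\int(\varpi-\one_D)\phi\,dz .
\]
On the support of $W$, the function $\omega'=\varpi-\one_D$ vanishes unless $|n|\le2R$, and it has the sign of $-n$. Hence
\[
J\asymp\iint W|\omega'||n|^{\beta-1}\,d\sigma\,d\theta ,
\]
and $J(0)\le1$. Since $\phi$ vanishes on $\partial D$ and $u$ is divergence free, $\dot J=\int\omega'(\partial_t+u\cdot\nabla)\phi\,dz$.

We insert \eqref{ndot} and \eqref{Ldot}. The drain vanishes on the support of $W$. For either sign of $\sigma$,
\[
2a\sgn\sigma-(1+\kappa/4)(2\sgn\sigma+\kappa)a\le-\kappa a/2 ,
\]
and this absorbs the error $C_A\kappa^2S$. The errors of order one are absorbed by $L'$. Thus
\[
\dot J\le-\beta L'J+C_\kappa L^2+C_\kappa\iint W|\omega'||n|^{\beta-2}\big(|u'|+e^{-9L}\big).
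\]

To bound the last integral, cut $\Gamma$ into arcs of $w$-length $\asymp\ell$. Near each arc, $W+1$ is comparable to a constant. There, after rescaling by $r$, the field $v-\bar v$ is $\epsilon K*f$, with $f$ the part of $\omega'$ near the arc, up to an error $O(\ell^{-1}\|f\|_1)$. By H\"older's inequality, this error obeys the first bound of Lemma \ref{layer} as well. Summing over the arcs, the term with $u'$ is at most $C_\kappa(J+L)$. So is the term with $e^{-9L}$, because $W^{1/\beta}\le e^{3L}$. Hence $\dot J\le-L'J+C_\kappa L^2$, and $J\le L^2$.

Where $\Lambda\ge\sqrt L$, the second bound of Lemma \ref{layer} now gives
\[
|u'|\le C_\kappa\big(L^2e^{-(\beta+2)\Lambda}\big)^{1/(\beta+1)}\le R .
\]
Combining this with \eqref{crude}, we obtain everywhere
\begin{equation}\label{uprime}
|u'|+e^{-9L}\le C_\kappa\sqrt L\,R .
\end{equation}

\smallskip
\noindent\emph{The tube $|n|\le R$ is a barrier.} Consider a particle with $|n|=R$, at depth at most $(1+2\kappa)L$. If $\Lambda\ge0$, then \eqref{ndot}--\eqref{uprime} and $\sqrt L\ll L'$ give
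\[
\frac d{dt}\log\big(|n|e^{\Lambda}\big)\le-L'-\frac{F_{\rm drain}}n .
\]
If $\Lambda\le0$, then $R=\kappa^2$. In this case $\dot n/n\le-a$ when $\sigma<0$, and $\dot n\le-\kappa S/2$ when $\sigma>0$ and $n=R$. So particles can leave the tube only through its outer side $n=-R$, at points with $\sigma>0$ and $\Lambda\le1$.

\smallskip
\noindent\emph{The stripped fluid does not return.} Let $\mathcal B(t)$ be the union of the two tubes and of the points of depth at least $(1+2\kappa)L$. It contains $\partial D(t)$, and $\varpi_0=\one_{D(0)}$ outside $\mathcal B(0)$. Suppose that $\varpi\ne\one_D$ at time $t$ on a particle outside $\mathcal B(t)$. That particle left $\mathcal B$ at a last time $t_1$, and there are two cases.
\begin{itemize}
\item It left through the outer side of an incoming tube, with $\Lambda\le1$. Then $\Lambda$ decreases while it remains in that collar. By (S1), it next crosses to the exit.
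\item It left at depth $(1+2\kappa)L$. Since $L'\ll S$, it was not in an incoming sector. It reaches an outgoing sector after a bounded change of depth. If that sector were a collar, (S1) and \eqref{ndot} would bring it into the tube after a further change $O(\log\frac1\kappa)$, while $\Lambda<0$. This contradicts the choice of $t_1$, so the sector is the exit.
\end{itemize}
Before reaching the exit, the particle has depth at least $(1-\kappa)L$, and it has $\Lambda\le1$ whenever it lies in a collar. Afterwards it stays well inside $\mathcal E$, by (S1) and (S2). Hence the closure of $\{\varpi\ne\one_D\}$ lies in the interior of $\mathcal Z$.

\smallskip
\noindent\emph{Estimate of the mass.} The set $\mathcal B$ has area at most $CLe^{-2(1-\kappa)L}$. Near the corner the relative speed is at most $CSr$. So the particles that visit depth $(1-\kappa)L$ during a unit time interval fill an area at most $CLe^{-2(1-\kappa)(1-\kappa^2)L}$. A stripped particle that is still at depth greater than $\sigma_1$ has $t-t_1\le C\epsilon^{-1}\log L$. By \eqref{slow}, the third number in \eqref{three} is at most $L^2e^{-\kappa L}$. The second is at most $\eta^{-4}Te^{-L(0)}$. Both are small, and the theorem follows. \qed

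\subsection{Concluding the proof of Theorem \ref{finite}}
By Theorem \ref{untruncated}, $\omega=\epsilon\varpi+\varrho+\omega_c$ solves the Euler equations on $[0,T]$, in the rotating frame. Its initial value is smooth, has mean zero, and is supported in $|z|\le2Q^{10}$. The numbers $Q$, $\rho^{-1}$ and $e^{L(0)}$ are absolute powers of $T$. By \eqref{c0} and the choice of $N$,
\[
\|\omega_c(0)\|_{C^j}\le C_1\sum_d\eta Td^\nu(T/d)^{C_0(j+2)}\le T^{2C_0(j+1)}\qquad(j\le k).
\]
This gives the bounds on $\omega_0$, with an absolute $C_*$.

The two points $\sigma=0$, $n=\pm3R$ lie outside $\mathcal Z$, at a distance at most $Ce^{-2L}$ from each other. The values of $\omega$ there differ by at least $\epsilon/2$. Hence
\[
\|\nabla\omega(t)\|_{L^\infty}\ge e^{L(t)}\ge\exp\big(\exp(\kappa\epsilon^{3/2}\sqrt t)\big).\qed
\]

\section{On the proofs of Theorems \ref{plane} and \ref{torus}}
Put $\gamma=1/(30C_*+5)$.

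\begin{proof}[Proof of Theorem \ref{torus}]
Let $\omega$ be the periodic solution of Theorem \ref{finite}, and let $B=C_*(2k+2)$. Then $T^{-B}\omega(T^{C_*}z,T^{-B}t)$ solves \eqref{euler} on $\T^2$, and its initial $C^k$ norm is at most $1$. At time $t=T^{B+1}$, its gradient is at least $T^{-B}\exp(\exp(c\sqrt T))$. For large $T$ this exceeds $\exp(\exp(t^{\gamma/k}))$.
\end{proof}

For the plane, we place rescaled solutions far apart, as in \cite{CZ}. We use the decoupling lemma of \cite[Section 2]{CZ}: if $u_1,u_2$ are solutions with data in $H^\infty$, then the solution with datum $u_1(0)+u_2(0,\cdot-x)$ differs from $u_1+u_2(\cdot-x)$ by a term that tends to zero in $C([0,t];H^s)$ as $x\to+\infty$, for all $t$ and $s$.

\begin{proof}[Proof of Theorem \ref{plane}]
Let $\omega$ be the planar solution of Theorem \ref{finite}, and put
\[
\omega^T(z,t)=T^{-6C_*}\omega(T^{-C_*}z,T^{-6C_*}t).
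\]
Its datum has mean zero, is supported in a disk of radius $T^{2C_*}$, and is $O(T^{-5C_*})$ in $C^k$. So for $T$ large in terms of $k$,
\[
\|u^T(0)\|_{H^k}+\|\omega^T(0)\|_{L^1}\le T^{-1},
\]
and
\[
\|\nabla\omega^T(t)\|_{L^\infty}\ge\exp(\exp(t^\gamma))+2\qquad\text{for }T^{6C_*+1/2}\le t\le T^{6C_*+1}.
\]
Take $T_n=2^n$ for $n\ge n_0$, with $k=k_n\to\infty$ slowly enough. These time intervals cover a half-line.

Let $\bar u_0\in H^\infty$ be arbitrary. We add to it, one at a time, translates of the fields $u^{T_n}(0)$. We choose the $n$-th translation so large that, up to time $T_n^{6C_*+1}$:
\begin{itemize}
\item the decoupling error changes $\nabla\omega$ by at most $2^{-n}$;
\item the support of the translated $\omega^{T_n}$ is disjoint from those of the earlier translates;
\item the vorticity gradient of the previous solution is at most $\frac12$ on that support.
\end{itemize}
The data converge in $H^\infty$. By continuous dependence, the limit solution satisfies \eqref{growth} for all large $t$. If $\bar u_0=0$, its vorticity is integrable. As $n_0\to\infty$ the limit datum tends to $\bar u_0$, which proves density.

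Finally, the data for which \eqref{growth} holds at some time $t>n$ form an open set, and we have just shown that it is dense. Baire's theorem gives the last assertion.
\end{proof}

\appendix
\section{}
We prove the four remaining lemmas. Auxiliary symbols are local to each subsection.

\subsection{Proof of Lemma \ref{steady}}
Consider the functions $0\le f\le1$ that are supported in $[-2,2]^2$, even in $x$ and in $y$, and nonincreasing in $|x|$. By reflection, $\partial_x\Delta^{-1}f\ge0$ for $x>0$. It follows that $\partial_y^2\Delta^{-1}f(0,y)\le1$ in the sense of distributions. So $\Psi_f=\Psi_0+\epsilon\Delta^{-1}f$ is strictly increasing in $|x|$, and $\Psi_f(0,\cdot)$ is strictly concave for $y>0$. Its maximum is at a point $y_*=1+O(\epsilon)$. The map sending $f$ to the indicator of $\{|y|<y_*,\ \Psi_f<\Psi_f(0,y_*)\}$ preserves our class and is weakly continuous. Schauder's theorem gives a fixed point $\one_{D_*}$.

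Expanding the kernel as in (B1) gives (b), with
\[
E=1-\frac\epsilon{2\pi}\int_{D_*\setminus B(p,r)}\frac{dx\,dy}{(z-p)^2}.
\]
This number is real by symmetry. Since $\partial_x\Delta^{-1}\one_{D_*}\ge0$ at $p+r$, we have $E\ge1-C\epsilon$. So near $p$, the domain $D_*$ meets the circle of radius $r$ in an arc of half-angle
\[
\beta=\arctan\sqrt{1+1/E}+O((\epsilon+r)/E).
\]
Then $dE/d|\sigma|=\frac\epsilon{2\pi}\sin2\beta$, which first gives $E\asymp S$. As $\sin2\beta=1-O(E^{-2})$, it then gives $|E-S|\le C$. The graph property and the bounds on $a_*-S$ and $\theta_*'$ follow near the corners. Elsewhere they follow from $\Psi=\Psi_0+O(\epsilon)$ in $C^1$. Indeed, on the arc of $U_0$ we have $\tanh\sigma=2y/(1+e^{y^2-1})$, which has positive derivative for $|y|<1$.

For higher derivatives we use the hodograph transform, as in \cite{KNS}. Near a point of the right arc, rescale space by $r$ and $\Psi-\Psi(p)$ by $r^2S$. The rescaled function $\psi$ is bounded in $C^{1,1/2}$. It satisfies $\partial_x\psi\ge c$ and $\Delta\psi=g(\psi)$, with $g$ bounded. Writing $x=X(y,\psi)$, we find
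\[
\partial_\psi\frac{1+X_y^2}{2X_\psi^2}-\partial_y\frac{X_y}{X_\psi}=g(\psi).
\]
This equation is uniformly elliptic and invariant under translations in $y$. Difference quotients and Schauder estimates bound every $\partial_y^jX$ in $C^{1,1/2}$. So the rescaled arcs are bounded in $C^\infty$. By (B2), the remainder in (b) is then $O(\epsilon+r)$ in the Lipschitz norm, which gives the bound on $a_*'$. The convergence as $\epsilon\to0$ follows by interpolation. \qed

\subsection{Proof of Lemma \ref{nonzero}}
Let $g(s)=Z_0(s)^2+1$. Then $g(-s)=\overline{g(s)}$, and $g(s)=\beta e^{-\sqrt2s}(1+O(e^{-\sqrt2s}))$ as $s\to\infty$, with $\beta\ne0$. We have
\[
2\pi\widehat{k_d}(\xi)=\int e^{-i\xi s'}\Phi\big(Z_d(s')^2+1\big)ds',\qquad\Phi(\zeta)=\int e^{i\xi s}\log\Big|1-\frac{g(s)}\zeta\Big|\,ds .
\]

Let $\xi=0$. On the arc, $\re g=x^2+1-y^2>0$, so $\int g>0$. For large $\zeta$, $\Phi(\zeta)=-\re(\zeta^{-1})\int g+O(|\zeta|^{-2})$. If $d$ is large, then $|y|\ll x$ on all of $Z_d$. Hence $\Phi<0$ there, and $\widehat{k_d}(0)<0$.

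Let $\xi\ne0$, and write $\zeta=|\beta|e^{-\sqrt2u+i\phi}$ with $u\to\infty$. On each half-line in $s$ we use the identity
\[
\log|1-e^{i\psi-\sqrt2t}|=\sqrt2\,t_-+\log|1-e^{i\psi-\sqrt2|t|}| .
\]
The terms linear in $u$ from the two half-lines cancel. We obtain
\[
\Phi(\zeta)=e^{i\xi u}\mathcal A(\phi-\arg\beta)+e^{-i\xi u}\mathcal A(\phi+\arg\beta)+\text{const}+o(1),\qquad\mathcal A(\psi)=-\sum_{n\in\mathbb Z}\frac{\sqrt2\cos n\psi}{2n^2+\xi^2}.
\]

Now let $d\to0$, and put $s_d=\log(1/d)/(2\sqrt2)$. Away from the endpoints of the following ranges, $Z_d(s')$ follows the linear saddle.
\begin{itemize}
\item For $0<\pm s'<s_d$, we have $u=|s'|+o(1)$ and $\phi=\pm\arg\beta+o(1)$.
\item For $s_d<\pm s'<2s_d$, both $u-(2s_d-|s'|)$ and $\phi$ tend to constants.
\end{itemize}
The range $|s'|>2s_d$ contributes $O(1)$. Therefore
\[
2\pi\widehat{k_d}(\xi)=s_d\big(2\mathcal A(0)+c_+e^{2i\xi s_d}+c_-e^{-2i\xi s_d}+o(1)\big).
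\]
The trigonometric polynomial in $s_d$ has mean $2\mathcal A(0)<0$. So $\widehat{k_d}(\xi)\ne0$ for some $d$. \qed

\subsection{Proof of Lemma \ref{layer}}
First let the arc lie on the real axis, and put $\bar f(x)=\int|f|\,dy$. Since $|f|\le1$,
\[
\|\bar f\|_\beta^\beta\le C\mathcal I,\qquad\int|f||y|^{\beta-2}dy\le C\Big(\int|f||y|^{\beta-1}dy\Big)^{1-1/\beta}.
\]
For every $s>0$ we have $\int|f(z')||z-z'|^{-1}dz'\le Cs+Cs^{-1/\beta}\|\bar f\|_\beta$. Optimizing in $s$ proves the second bound. By H\"older's inequality, the first bound follows once we show that
\begin{equation}\label{maximal}
|K*f|(x,y)\le C|y|+\mathcal N(x),\qquad\|\mathcal N\|_\beta\le C\|\bar f\|_\beta .
\end{equation}

Let $P$ be the Poisson kernel, and put $g(x)=\int P_{|y'|}(x-x')f(z')\,dz'$. Define $\bar g$ in the same way from $|f|$. By duality with the maximal function, $\|\bar g\|_\beta\le C\|\bar f\|_\beta$.

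Take $y>0$, and in the kernel $1/(z-z')$ replace $z'$ by $x'-i|y'|$. The result is the Cauchy integral of $g$, whose vertical maximal function has $L^\beta$ norm at most $C\|g\|_\beta$. The replacement changes the kernel only for $y'>0$, and then by $2y'/(|z-z'||z-\bar z'|)$. If $|z-z'|\le y'/2$, then $|z-z'|\le y$, and this region contributes at most $Cy$. Otherwise the change is at most $CP_{y'}(x-x')$, which contributes at most $C\bar g(x)$. This proves \eqref{maximal}.

For a curved arc, let $\zeta=x+iy$, where $x$ is arclength. Up to a factor of modulus one depending only on $z$, the kernel is $(\zeta-\zeta')^{-1}+O(1+|y|/|\zeta-\zeta'|)$. The error contributes $C(\|f\|_1+|y|)$, which is compatible with \eqref{maximal}. \qed

\subsection{Proof of Lemma \ref{cores}}
We combine the energy method for nearly circular vortices, see \cite{Mey}, with high moments, as in \cite{ISG}. We argue by continuity. Assume that each core lies within $\rho$ of its center of mass, that the outer centers have moved by at most $Q/10$, and that the ring lies in $|z|\ge Q^{10}/2$. The ring moves with speed $O(Q^{-8})$, so the last assumption improves at once.

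\smallskip
\noindent\emph{Estimate of the energy.} Fix one core and call it $f$. Rescale time so that $\int f=1$, and center the coordinates at its center of mass. Put $s=\rho^{10}$ and $B=Q^{10}$. Then $0\le f\le1/(\pi s^2)$, and the time interval has length at most $B$. The core is transported by
\[
K*f+\nabla^\perp\psi+\mathbf e(t).
\]
Here $\psi$ is the stream function of everything else, minus its affine part at the origin. It satisfies $|\nabla^2\psi|+|\nabla^3\psi|\le B$ and $|\partial_t\psi|\le B^2|z|^2$. In the last bound, the fast self-rotation of the other cores drops out by the antisymmetry of $K$. The vector $\mathbf e$ satisfies $|\mathbf e|\le CBm_2$, where $m_2=\int|z|^2f$.

The time derivative of $\frac12\int f\Delta^{-1}f+\int\psi f$ is $\int(\partial_t\psi+\mathbf e\cdot\nabla\psi)f=O(B^2m_2)$. So the energy deficit relative to the disk,
\[
\mathcal D=\frac14+\iint\log\frac{|z-z'|}s\,f(z)f(z'),
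\]
satisfies $\mathcal D\le CB^3(s^2+\sup m_2)\le1$.

The negative part of the logarithm has a bounded integral against $f$. Hence half of the mass lies within $Cs$ of some point $z_0$. Let $\mathsf m$ be the mass outside $B(z_0,C's)$. By the Riesz rearrangement inequality, pairs of points inside this disk contribute at least $-\frac14-C\mathsf m$ to the double integral. The other pairs contribute at least $\mathsf m(\log(C'/2)-C)$. For $C'$ large, we get $\mathsf m\le\mathcal D$. Thus $m_2\le Cs^2+4\rho^2\mathcal D$. Since $B^3\rho^2\ll1$, we conclude that $m_2\le Cs^2$.

\smallskip
\noindent\emph{Estimate of the support.} The function $\phi=|z|^{20}e^{40\pi\psi}$ satisfies $(K(z)+\nabla^\perp\psi)\cdot\nabla\phi=0$. The symmetrization of $\nabla\phi(z)\cdot(K(z-z')-K(z))$ in $z,z'$ is at most $C\max(|z|,|z'|)^{17}\min(|z|,|z'|)$. So $Y=\int\phi f$ obeys
\[
\dot Y\le CB^2\rho^2Y+CsY^{17/20},
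\]
and $Y^{3/20}\le CBs\le\rho^9$. The mass outside $|z|\le\rho/8$ is therefore at most $Cs^4$, and it generates a velocity $O(s)$. On $\rho/4\le|z|\le\rho$, the velocity is thus $K(z)+\nabla^\perp\psi+O(s\rho^{-2})$. Along a trajectory there, $\log\phi$ changes by at most $CB(B^2\rho^2+s\rho^{-3})\ll1$. So the core stays in $|z|\le\rho/2$.

\smallskip
\noindent\emph{Estimate of the centers.} The central core is centered at the origin, by symmetry. In units of $Q$, the four outer centers solve the point vortex system up to an error $O(Q^{-2})$. Our constants satisfy
\[
x_1+4(1-\lambda)x_2=x_2+4\lambda x_1=1,
\]
which says that the initial rhombus is at rest in the rotating frame.

The stability of such rhombi is studied in \cite{R}; we check what we need directly. Multiply the two independent positions by $1+\zeta_1$ and $1+\zeta_2$. The linearized system is $\dot{\bar\zeta}=i(\frac12\bar\zeta+\mathsf B\zeta)$, where $\mathsf B$ is a real $2\times2$ matrix. By homogeneity, $\mathsf B$ has the eigenvalue $\frac12$. Its trace is $\frac12(x_1+x_2)+\frac18(2\lambda-1)\approx0.37$, so the other eigenvalue lies in $(-\frac12,\frac12)$. An eigenvalue $b$ gives the frequency $\sqrt{1/4-b^2}$. Hence linear perturbations grow at most linearly, and $|\zeta|\le CT^2Q^{-2}$.

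Since $x_2-x_1=\frac14$, the rhombus and the rotation of the frame together generate the stream function
\[
\tfrac14\re z^2-\tfrac14|z|^2+O(|z|^4Q^{-2})=-\tfrac12y^2+O(|z|^4Q^{-2}),
\]
up to a constant. The central core generates $\log|z|+O(\rho^2)$. So $v_{\rm ext}$ and its derivatives up to order $N+3$ are $O(T^6Q^{-2})$ on $\frac1{10}\le|z|\le T^2$, which is at most $\eta^3$. \qed

\end{document}
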